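\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}

\newcommand{\bc}{\mathbf{C}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\CB}{\mathscr{B}}
\newcommand{\CZ}{\mathscr{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\PGL}{\mathrm{PGL}}
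\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{Lusztig data and the crystal of a spherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sakellaridis and Wang attach a crystal to each affine spherical $G$-variety whose dual group is $G^\vee$. Its elements come from central fibers of Zastava spaces, and its weights govern the intersection complex of the arc space. They conjectured that it is the crystal of a finite-dimensional representation of $G^\vee$, and proved this in the minuscule case. We prove the conjecture in general. The proof gives every component of a central fiber a Lusztig datum for each reduced expression of the longest Weyl group element. It also shows that the crystal operators can be calculated by bracketing rules. We work out a family of non-minuscule examples.
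\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group. The crystal of an irreducible representation of the dual group $G^\vee$ can be realized on Mirkovi\'c--Vilonen (MV) cycles in the affine Grassmannian of $G$ \cite{BG}. Sakellaridis and Wang \cite{SW} found a relative version of this. They start with an affine spherical $G$-variety $X$, possibly singular, whose dual group is all of $G^\vee$, and build a crystal $\fB_X$ from certain components of the central fibers of its Zastava spaces. They then describe the intersection complex of the arc space of $X$ by an Euler product indexed by elements of $\fB_X$. The earlier calculations in \cite{BFGM,BNS}, and the relative Langlands program \cite{BZSV}, suggest that such products should come from $L$-factors. Accordingly, they conjecture that $\fB_X$ is the crystal of a finite-dimensional representation $V_X$ of $G^\vee$.

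The difficulty is that the operators on $\fB_X$ are constructed one simple root at a time, with no evident relation between different roots. Sakellaridis and Wang determine the highest weights that $V_X$ would have. They prove the conjecture when the highest weights coming from the open $G$-orbit are minuscule, which includes the case where that orbit is affine. We know of no later progress. Our main result, Theorem \ref{th:main}, proves the conjecture for every $X$. It matches each relevant component with an explicit MV cycle, and so counts these components by weight multiplicities. We work over $\bc$, and treat positive characteristic in \S\ref{ss:charp}.

The proof is phrased in terms of the PBW realization of crystals, due to Lusztig \cite{Lus}, which is also used by Salisbury, Schultze and Tingley \cite{SST}. There a crystal element is a family of Lusztig data, one for each reduced expression of $w_0$, tied together by rank two rules. Each operator can then be identified using a word in which it changes only the first entry. We show that every component of a central fiber carries such a family, and that the Sakellaridis--Wang operators have this first-entry property. It follows that $\fB_X$ is a covering of a union of highest weight crystals. A count at one extremal weight shows that the covering is trivial.

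The definition of crystal operators by reduction to a rank one Levi subgroup is due to Braverman and Gaitsgory \cite{BG}, and the Lusztig data of MV cycles to Kamnitzer \cite{K1,K2}. The dimension estimate and the crystal structure in \S\ref{ss:rankone} are results of \cite{SW}; we reprove them in the form we need. MV cycles are compared with the boundary strata of $X$ in \cite{GN,SW}. Our new step is to make the comparison on the open stratum. There the components can have positive codimension in the MV cycles, and we use a version of Kleiman's transversality argument \cite{Kl} to show that they are nevertheless in general position.

\section{Background}

Let $G$ be a connected reductive group over $\bc$ with Borel subgroup $B=TN$. Let $\alpha_i$ and $\alpha_i^\vee$, for $i\in I$, be the simple roots and coroots, $P_i\supset B$ the minimal parabolic subgroups, $\rho$ the half-sum of the positive roots, and $W$ the Weyl group, with longest element $w_0$. The cocharacter lattice $\Lambda$ of $T$ is the weight lattice of $G^\vee$. For dominant $\theta\in\Lambda$, let $V(\theta)$ be the irreducible $G^\vee$-module of highest weight $\theta$. Put $\cO=\bc[\![t]\!]$ and $F=\bc(\!(t)\!)$. Subsets of the affine Grassmannian carry their reduced structure.

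\subsection{Crystals}

All our crystals are seminormal. Thus a \emph{crystal} is a set with a map $\wt$ to $\Lambda$ and, for each $i$, a partition into \emph{$i$-strings} $(b_0,\dots,b_n)$ satisfying
\[
\wt(b_j)=\wt(b_0)-j\alpha_i^\vee,\qquad \langle\alpha_i,\wt(b_0)\rangle=n .
\]
We call $n$ the length of the string. The operator $f_i$ sends $b_j$ to $b_{j+1}$, the operator $e_i$ goes the other way, and $\varphi_i(b_j)=n-j$. The dual crystal is obtained by negating the weights and reversing the strings.

Let $\CB(\theta)$ be the crystal of $V(\theta)$. It is connected, and its lowest weight element is the only one with $\varphi_i=0$ for all $i$. Put $\CZ=\bigsqcup_\theta\CB(\theta)$. The dual of $\CB(\theta)$ is uniquely isomorphic to $\CB(-w_0\theta)$, so $\CZ$ has a duality $z\mapsto z^\vee$. For $\mu\in\Lambda$, let $z_\mu$ be the element of weight $\mu$ in $\CB(\theta)$, where $\theta$ is the dominant element of $W\mu$. Then $z_\mu^\vee=z_{-\mu}$. If $\langle\alpha_i,\mu\rangle=1$, then $(z_\mu,z_{s_i\mu})$ is an $i$-string.

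\begin{Definition}
A map of crystals is a \emph{covering} if it preserves weights and, for every $i$, sends each $i$-string bijectively onto an $i$-string.
\end{Definition}

\begin{Lemma}\label{lem:cover}
All fibers of a covering of $\CB(\theta)$ have the same cardinality.
\end{Lemma}

\begin{proof}
If $f_iz$ is defined, then $f_i$ and $e_i$ are inverse bijections between the fibers over $z$ and $f_iz$. Now use connectedness of $\CB(\theta)$.
\end{proof}

\subsection{MV cycles and Lusztig data}

Let $\Gr=G(F)/G(\cO)$, with base point $o$. It is partitioned by the orbits $\Gr^\theta=G(\cO)t^\theta o$ with $\theta$ dominant. For each $w\in W$ it is also partitioned by the orbits $S_w^\mu=wN(F)w^{-1}t^\mu o$ with $\mu\in\Lambda$. Write $S^\lambda=S_e^\lambda$.

An \emph{MV cycle} of type $\theta$ and weight $\lambda$ is an irreducible component $Z$ of $\Gr^\theta\cap S^\lambda$. It is stable under $B(\cO)$ and has dimension $\langle\rho,\lambda-w_0\theta\rangle$ \cite{MV}. Let $\mu_w(Z)$ be the coweight $\mu$ for which $S_w^\mu$ contains a dense open subset of $Z$. Given a reduced word $\ii=(i_1,\dots,i_\ell)$ for $w_0$, put $w_{(r)}=s_{i_1}\cdots s_{i_r}$, with $w_{(0)}=e$, and $\beta_r=w_{(r-1)}\alpha_{i_r}^\vee$. There are integers $c_r\ge0$ with
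\begin{equation}\label{eq:datum}
\mu_{w_{(r-1)}}(Z)-\mu_{w_{(r)}}(Z)=c_r\beta_r\qquad(1\le r\le\ell).
\end{equation}
The tuple $c^\ii(Z)=(c_1,\dots,c_\ell)$ is the \emph{$\ii$-Lusztig datum} of $Z$.

\begin{Theorem}[\cite{K1,K2}]\label{th:kam}
The MV cycles of type $\theta$ can be identified with the elements of $\CB(\theta)$, preserving weights, so that the following hold.
\begin{enumerate}
\item For each $\ii$, the map $Z\mapsto c^\ii(Z)$ is injective on $\CB(\theta)$.
\item If $i_1=i$, then $\varphi_i(Z)=c_1$. When $c_1>0$, the operator $f_i$ subtracts one from $c_1$ and fixes the other entries.
\item The data for different words are related by the piecewise linear maps that relate the PBW parametrizations of $B(\infty)$ for $G^\vee$.
\end{enumerate}
\end{Theorem}

These data are measured from the lowest weight element. So our $e_i$, where it is defined, is the operator called $f_i$ in \cite{SST}.

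\subsection{Spherical varieties and central fibers}\label{ss:sph}

Let $X$ be a normal affine variety with a right $G$-action and an open $B$-orbit $X^\circ=x_0B$. Let $H$ be the stabilizer of $x_0$, so that $X^\bullet=H\backslash G$ is the open $G$-orbit. We make the assumptions of \cite{SW}, which express that the dual group of $X$ is $G^\vee$:
\begin{itemize}
\item[(A1)] $B$ acts simply transitively on $X^\circ$;
\item[(A2)] $H_i:=H\cap P_i$ is isomorphic to $\Gm$ for every $i$.
\end{itemize}
By (A1), multiplication $H\times B\to G$ is an open immersion. So $H$ is connected, and $H_i$ acts simply transitively on an open subset of $P_i/B\cong\bp^1$. Hence (A2) is equivalent to the condition, used in \cite{SW}, that the quotient of $X^\circ P_i$ by the radical of $P_i$ is $\Gm\backslash\PGL_2$.

The irreducible components of $X^\bullet\setminus X^\circ$ are divisors, called \emph{colors}. Let $\cD$ be the set of colors. Exactly two of them, $D_i^+$ and $D_i^-$, meet the open set $X^\circ P_i=H_i\backslash P_i$. They correspond to the two fixed points of $H_i$ on $P_i/B$. All other colors are $P_i$-stable. No color is $G$-stable, so every color is $D_i^\pm$ for at least one $i$. Put
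\[
\delta_i=D_i^++D_i^-\in\bz^\cD .
\]
A character $\chi$ of $B$ is a function on $X^\circ\cong B$, hence a rational function $f_\chi$ on $X$. Define a homomorphism $\nu\colon\bz^\cD\to\Lambda$ by $\langle\chi,\nu(D)\rangle=\operatorname{ord}_Df_\chi$.

Since $X$ is affine, the set
\[
\Gr_H=H(F)o=\{go: x_0g\in X^\bullet(\cO)\}
\]
is locally closed in $\Gr$. The \emph{central fiber} of weight $\lambda$ for $X^\bullet$ is
\[
Y^\lambda=\Gr_H\cap S^\lambda .
\]
Write $y\in Y^\lambda$ as $go$ with $g\in B(F)$. The arc $x_0g\in X^\bullet(\cO)$ has its generic point in $X^\circ$. Let $m_D(y)\ge0$ be its order of contact with the color $D$, and put
\[
\deg y=\sum_Dm_D(y)D,\qquad |\deg y|=\sum_Dm_D(y).
\]

\begin{Lemma}\label{lem:basic}
For $y\in Y^\lambda$ we have $\lambda=\nu(\deg y)$, and $\deg y=0$ only for $y=o$. The set $Y^\lambda$ is of finite type, and $\deg$ is locally constant on it.
\end{Lemma}

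\begin{proof}
The first claim follows by computing the valuation of $f_\chi(x_0g)=\chi(g)$. If $\deg y=0$, then the arc lies in $X^\circ$, so $g\in B(\cO)$.

The ideal of $X\setminus X^\circ$ contains a $B$-eigenvector $f_\chi$, and then $\langle\chi,\nu(D)\rangle>0$ for all $D$. So a combination of the $m_D$ with positive coefficients is constant on $Y^\lambda$. The $m_D$ are therefore bounded and, being upper semicontinuous, locally constant. Finally, fix a faithful representation of $G$. Its matrix entries on $B\cong X^\circ$ have poles of finite order along the colors. Hence the poles of the entries of $g^{\pm1}$ are bounded on $Y^\lambda$.
\end{proof}

\begin{Definition}
The \emph{defect} of an irreducible constructible subset $A\subset Y^\lambda$ is
\[
\df A=|\deg A|-2\dim A .
\]
An irreducible component of $Y^\lambda$ is \emph{critical} if its defect is $1$. Let $\fB^+$ be the set of critical components for all $\lambda$, with $\wt(b)=\lambda$. Let $\fB^-=\{b^\vee:b\in\fB^+\}$ be a second copy, with weights and degrees negated. Put $\fB=\fB^+\sqcup\fB^-$.
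\end{Definition}

Sakellaridis and Wang make $\fB$ into a crystal; we give the construction in Definition \ref{def:crystal}. Their crystal $\fB_X$ also has elements coming from the boundary $X\setminus X^\bullet$, and they determine these completely.

\begin{Theorem}[{\cite[\S7]{SW}}]\label{th:boundary}
The crystal $\fB_X$ is the disjoint union of $\fB$ and of finitely many crystals of the form $\CB(\theta)\sqcup\CB(\theta)^\vee$.
\end{Theorem}

\begin{Conjecture}[{\cite[\S7]{SW}}]\label{conj}
The crystal $\fB_X$ is isomorphic to the crystal of a finite-dimensional $G^\vee$-module.
\end{Conjecture}

Theorem \ref{th:boundary} reduces the conjecture to the same statement for $\fB$. It is the only result of \cite{SW} that our proof uses.

\section{Examples: Finding critical components by hand}

The examples in this section are not used in the proof. Colors correspond to $H$-stable prime divisors in $G/B$. A point $ho\in\Gr_H$ gives the arc $h^{-1}B$ in $G/B$, well defined up to $H(\cO)$, and $\deg(ho)$ records the contact of this arc with the colors.

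\begin{Example}
Let $G=\PGL_2$, and let $H\cong\Gm$ be a torus not contained in $B$. Then $\Gr_H\cong\bz$. The point $k$ has degree $kD^+$ if $k\ge0$ and $|k|D^-$ if $k\le0$, so its defect is $|k|$. There are two critical components, and $\fB$ is the crystal of two copies of the standard representation of $\mathrm{SL}_2$.
\end{Example}

\begin{Example}\label{ex:family}
Let $G_0$ be a simple adjoint group and $G=G_0\times\Gm$. Let $N^-$ be the unipotent subgroup opposite to $N$, and let $\psi\colon N^-\to\bc$ be the sum of the simple root coordinates. The group
\[
\{(u\rho^\vee(a),a): u\in\ker\psi,\ a\in\Gm\}
\]
acts simply transitively on the subset $\{\psi\ne0\}$ of the open cell $N^-\subset G/B$. Let $H$ be a conjugate of this group for which $HB$ is open.

The colors are the Schubert divisors $D_i$, for $i\in I$, and the closure $D_0$ of $\ker\psi$. A general fiber of $G/B\to G/P_i$ meets $D_0$ and $D_i$ once each, and meets no other color. So (A2) holds and $\delta_i=D_0+D_i$. The identities in Lemma \ref{lem:deg}(1) give
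\[
\nu(D_0)=(\rho^\vee,\pm1),\qquad \nu(D_i)=\alpha_i^\vee-\nu(D_0).
\]
These coweights are linearly independent, so $H\backslash G$ is quasi-affine \cite{Kn}. Let $X$ be its affine closure. Once $G_0$ has rank at least two, $\nu(D_0)$ is not minuscule.

Take $G_0=\PGL_3$. Then $G/B=\{(p,l):\sum p_jl_j=0\}\subset\bp^2\times\bp^2$, and the colors are
\[
D_1=\{p_1=0\},\qquad D_2=\{l_3=0\},\qquad D_0=\{p_2l_3=p_1l_2\}.
\]
The intersection $D_1\cap D_2$ consists of two lines, both contained in $D_0$. A general arc centered on either line has degree $D_0+D_1+D_2$. Such arcs have codimension $2$ among all arcs, while their $H(\cO)$-orbits have codimension $3$. So we find two curves of defect $1$ with the same degree. We will see in \S\ref{sec:ex} that they account for the zero weight space of the adjoint representation.
\end{Example}

\section{Results}

\subsection{Lusztig data of components}\label{ss:data}

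A component of $Y^\lambda$ is usually much smaller than an MV cycle containing it. So we first describe Lusztig data by functions whose invariance properties can be checked point by point.

For a dominant character $\varpi$ of $T$, let $L(\varpi)$ be the irreducible $G$-module of highest weight $\varpi$. Let $v_{w\varpi}$ be an extremal vector, and let $L_w(\varpi)$ be the span of $Bv_{w\varpi}$. For $y=go$, put
\[
M_{w,\varpi}(y)=\min\{\val(g^{-1}v): v\in L_w(\varpi)\},
\]
where $\val$ is the $t$-adic valuation on $L(\varpi)\otimes F$. This is the largest $m$ for which $g^{-1}(L_w(\varpi)\otimes\cO)\subset t^mL(\varpi)\otimes\cO$. Hence $M_{w,\varpi}$ is upper semicontinuous, and is invariant under $Q(\cO)$ for any algebraic subgroup $Q$ that preserves $L_w(\varpi)$. In particular it is $B(\cO)$-invariant, and
\begin{equation}\label{eq:inv}
M_{w,\varpi}\text{ is $P_i(\cO)$-invariant whenever }s_iw<w .
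\end{equation}

If $go\in S_w^\mu$, then $\val(g^{-1}v_{w\varpi})=-\langle w\varpi,\mu\rangle$. An MV cycle $Z$ is $B$-stable, so the minimum of $M_{w,\varpi}$ on $Z$ equals the minimum of $\val(g^{-1}v_{w\varpi})$ on $Z$. That minimum is $-\langle w\varpi,\mu_w(Z)\rangle$. Fix a finite set $\Pi$ of dominant characters that spans the rational character space of $T$.

\begin{Definition}
For an MV cycle $Z$, put
\[
Z^\circ=\{y\in Z: M_{w,\varpi}(y)=-\langle w\varpi,\mu_w(Z)\rangle\text{ for all }w\in W,\ \varpi\in\Pi\}.
\]
\end{Definition}

The set $Z^\circ$ is dense, open and $B(\cO)$-stable in $Z$. Any one of its points determines $\theta$ and all $\mu_w(Z)$. So the sets $Z^\circ$ are pairwise disjoint, by Theorem \ref{th:kam}(1).

The action of $P_i$ on $P_i/B$ gives a map $P_i\to\PGL_2$. Since $\Gr=P_i(F)/P_i(\cO)$ as a set, we get a $P_i(F)$-equivariant map $q_i$ from $\Gr$ to the vertices of the Bruhat--Tits tree of $\PGL_2(F)$. Its restriction to each $S^\lambda$ is a morphism to the affine Grassmannian of $\PGL_2$. Let $d_i(y)$ be the distance from $q_i(y)$ to $q_i(o)$.

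\begin{Lemma}\label{lem:string}
Let $Z,Z'$ be MV cycles and let $y\in Z^\circ$.
\begin{enumerate}
\item The $i$-string through $Z$ has length $d_i(y)$.
\item If $P_i(\cO)y$ meets $(Z')^\circ$, then $Z'$ lies on the $i$-string through $Z$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a reduced word $\ii$ with $i_1=i$.

(1) Write $y=upt^\kappa o$, where $u$ is an $F$-point of the unipotent radical of $P_i$, $p\in P_i(\cO)$, and $\langle\alpha_i,\kappa\rangle\ge0$. Then $d_i(y)=\langle\alpha_i,\kappa\rangle$. The unipotent radical acts trivially on $L_{s_i}(\varpi)$, whose weights run from $\varpi$ to $s_i\varpi$. So $M_{s_i,\varpi}(y)=-\langle\varpi,\kappa\rangle$, and $\mu_{s_i}(Z)=s_i\kappa$. By Theorem \ref{th:kam}(2) and \eqref{eq:datum}, the length of the string is
\[
2c_1-\langle\alpha_i,\wt Z\rangle=-\langle\alpha_i,\mu_{s_i}(Z)\rangle=d_i(y).
\]

(2) The cycles have the same type, since $P_i(\cO)\subset G(\cO)$. For $r\ge1$ we have $s_iw_{(r)}<w_{(r)}$, so \eqref{eq:inv} gives $\mu_{w_{(r)}}(Z)=\mu_{w_{(r)}}(Z')$. Thus $c^\ii(Z)$ and $c^\ii(Z')$ agree except possibly in the first entry. By Theorem \ref{th:kam}, the $i$-strings through $Z$ and $Z'$ have the same bottom element.
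\end{proof}

The next lemma is Kleiman's argument. No general translate is needed, because $H$ and $B$ are already in general position.

\begin{Lemma}\label{lem:trans}
Let $A,A'\subset\Gr^\theta$ be irreducible and locally closed, with $A$ stable under $H(\cO)$ and $A'$ stable under $B(\cO)$. Then every irreducible component of $A\cap A'$ has dimension $\dim A+\dim A'-\dim\Gr^\theta$.
\end{Lemma}

\begin{proof}
For large $m$, the group $G(\cO)$ acts on $\Gr^\theta$ through $G_{[m]}=G(\cO/t^m)$. The action map $a\colon G_{[m]}\times A'\to\Gr^\theta$ is equivariant and its target is homogeneous, so it is flat. Hence $a^{-1}(A)$ has pure dimension
\[
\dim G_{[m]}+\dim A'+\dim A-\dim\Gr^\theta .
\]
By (A1), multiplication $H_{[m]}\times B_{[m]}\to G_{[m]}$ is an open immersion. The part of $a^{-1}(A)$ lying over its image is isomorphic to $H_{[m]}\times B_{[m]}\times(A\cap A')$, by the map $(hg,y)\mapsto(h,g,gy)$.
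\end{proof}

\begin{Proposition}\label{prop:Z}
For every irreducible component $b$ of $Y^\lambda$ there is a unique MV cycle $Z(b)$ such that $Z(b)^\circ$ contains a dense open subset of $b$. It has weight $\lambda$.
\end{Proposition}

\begin{proof}
Choose $\theta$ so that $b'=b\cap\Gr^\theta$ is dense in $b$. Then $b'$ is an irreducible component of $Y^\lambda\cap\Gr^\theta$. Choose an irreducible component $A$ of $\Gr_H\cap\Gr^\theta$ and an MV cycle $Z$ that both contain $b'$. Since $H$ is connected, $A$ is $H(\cO)$-stable. Also $b'$ is a component of $A\cap Z$.

Suppose $b'$ misses $Z^\circ$. Then it lies in an irreducible component $A'$ of $Z\setminus Z^\circ$. This set is $B(\cO)$-stable, and $b'$ is also a component of $A\cap A'$. Applying Lemma \ref{lem:trans} twice gives $\dim A'=\dim Z$, which is false. So $b'$ meets $Z^\circ$. Uniqueness holds because the sets $Z^\circ$ are disjoint.
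\end{proof}

We define the $\ii$-Lusztig datum of $b$ to be $c^\ii(Z(b))$. By Theorem \ref{th:kam}(3), these data obey the rank two rules as $\ii$ varies.

\subsection{Reduction to rank one}\label{ss:rankone}

Fix $i$ and an isomorphism $\eta\colon\Gm\to H_i$. Choose the coordinate $z$ on $P_i/B$ so that $\eta(a)$ acts by $z\mapsto az$ and the coset $B$ is $z=1$. Label the colors so that $D_i^+$ corresponds to $z=\infty$ and $D_i^-$ to $z=0$.

Vertices of the tree are now balls in $F$, with $q_i(o)=\cO$. Each ball is uniquely of the form
\[
t^k(u+t^n\cO),\qquad k\in\bz,\quad n\ge0,\quad u\in(\cO/t^n)^\times,
\]
where $u=1$ if $n=0$. Put $j=\min\{n,\val(u-1)\}$ if $k=0$, and $j=0$ otherwise. The vertices with given $(k,n,j)$ form an irreducible variety $C(k,n,j)$ of dimension $n-j$, which we call a \emph{cell}.

The path from $\cO$ to a vertex of this cell has length $|k|+n$, and exactly $j$ of its steps lead toward the end $z=1$. On $S^\lambda$, the Busemann function of that end takes the value $\langle\alpha_i,\lambda\rangle$. So if $y\in S^\lambda$ and $q_i(y)\in C(k,n,j)$, then
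\begin{equation}\label{eq:tree}
d_i(y)=|k|+n,\qquad\langle\alpha_i,\lambda\rangle=|k|+n-2j .
\end{equation}
We also use the following observation. If $y\in S^\lambda$, $p\in P_i(F)$ and $py\in S^{\lambda'}$, then
\begin{equation}\label{eq:char}
\langle\chi,\lambda'-\lambda\rangle=\val\chi(p)\quad\text{for every character $\chi$ of $P_i$.}
\end{equation}
A coweight is determined by its pairings with these characters and with $\alpha_i$.

The identities in the first part of the next lemma are standard \cite{Lun}.

\begin{Lemma}\label{lem:deg}
\hfill
\begin{enumerate}
\item The point $\eta(t)^{\pm1}o$ has degree $D_i^\pm$, and $\eta^{\pm1}$ is conjugate to $\nu(D_i^\pm)$. Moreover $\langle\alpha_i,\nu(D_i^\pm)\rangle=1$ and $\nu(\delta_i)=\alpha_i^\vee$.
\item If $y\in Y^\lambda$, $h\in H_i(F)$ and $hy\in Y^{\lambda'}$, then $|\deg hy|-|\deg y|=\langle\alpha_i,\lambda'-\lambda\rangle$.
\item If in addition $h\in H_i(\cO)$, then $\lambda'=\lambda+m\alpha_i^\vee$ and $\deg hy=\deg y+m\delta_i$ for some $m\in\bz$.
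\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Write $\eta(t)^{\pm1}=gp$ with $g\in B(F)$ and $p\in P_i(\cO)$. The arc $x_0g=x_0p^{-1}$ lies in $H_i\backslash P_i$, and the arc $p^{-1}B$ in $P_i/B$ is $z=t^{\mp1}$. This gives the degree. Then \eqref{eq:tree}, with $(k,n,j)=(\pm1,0,0)$, gives $\langle\alpha_i,\nu(D_i^\pm)\rangle=1$.

The cocharacter $\eta$ is $P_i$-conjugate to some $\kappa\in\Lambda$ with $\langle\alpha_i,\kappa\rangle=1$. So $\eta^{-1}$ is $P_i$-conjugate to $-s_i\kappa=\alpha_i^\vee-\kappa$. By \eqref{eq:char}, $\nu(D_i^+)=\kappa$ and $\nu(D_i^-)=\alpha_i^\vee-\kappa$.

(2) Write $y=go$ and $hg=g'p$, with $g,g'\in B(F)$ and $p\in P_i(\cO)$. Then $x_0g=x_0g'p$, so the two arcs have the same contact with every $P_i$-stable color. Thus $\deg hy-\deg y$ is a combination of $D_i^+$ and $D_i^-$. Apply $\nu$, pair with $\alpha_i$, and use (1).

(3) The statement about $\lambda'$ holds because $P_i(\cO)$ is connected. Let $D=D_i^\pm$. Since $\operatorname{Pic}G$ is finite, there is $\Delta\in\bc[G]$ whose divisor is $r$ times the preimage of $D$, for some $r>0$. This function is invertible on the connected group $H\times B$, so it is a scalar multiple of a character $(\chi,\omega)$ there. Its restriction to $P_i$ is a section of a line bundle of degree $\langle\omega,\alpha_i^\vee\rangle$ on $P_i/B$, with a single zero of order $r$. Hence $\langle\omega,\alpha_i^\vee\rangle=r$.

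Write $y=go=h_0o$ with $g\in B(F)$ and $h_0\in H(F)$. Then $h_0^{-1}g\in G(\cO)$ lifts the arc $x_0g$, so
\[
r\,m_D(y)=\val\Delta(h_0^{-1}g)=\langle\omega,\lambda\rangle-\val\chi(h_0).
\]
Replacing $h_0$ by $hh_0$ does not change the last term. So $m_D$ increases by $m$. The other multiplicities are unchanged, as in (2).
\end{proof}

Let $v_n=1+t^n\cO$, so that $C(0,n,n)=\{v_n\}$. The $H_i(F)$-orbit of $v_n$ is the union of the cells with second index $n$. Its stabilizer $K_n$ is $\eta(1+t^n\cO)$ for $n>0$, and $\eta(\cO^\times)$ for $n=0$. In both cases it is connected.

Let $E$ be an irreducible component of $Y^\kappa\cap q_i^{-1}(v_n)$, for some $\kappa$. By \eqref{eq:tree} and \eqref{eq:char}, $K_n$ acts on this intersection, so it preserves $E$. For a cell $C=C(k,n,j)$, put
\[
E_C=\bigl(H_i(F)E\bigr)\cap q_i^{-1}(C).
\]
This is the image of the injective morphism
\begin{equation}\label{eq:param}
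C\times E\to\Gr_H,\qquad \bigl(t^k(u+t^n\cO),\,y\bigr)\mapsto\eta(t^ku)y,
\end{equation}
where $u$ is represented by a polynomial of degree less than $n$, or by $1$ if $n=0$. So $E_C$ is irreducible and constructible, of dimension $\dim E+n-j$. It lies in a single $Y^\lambda$, again by \eqref{eq:tree} and \eqref{eq:char}. Lemma \ref{lem:deg}(2) gives
\begin{equation}\label{eq:defect}
|\deg E_C|=|\deg E|+|k|+2(n-j),\qquad \df E_C=\df E+|k| .
\end{equation}

Each $Y^\lambda$ is of finite type, so it is a finite union of sets $E_C$. Therefore each irreducible component $b$ of $Y^\lambda$ is the closure of some $E_C$. The pair $(E,C)$ is unique: $C$ is the cell containing the image of a general point of $b$, and $E$ is recovered by moving such points to $q_i^{-1}(v_n)$. We call $(E,C)$ the \emph{$i$-presentation} of $b$.

\begin{Lemma}\label{lem:bottom}
Let $b$ be a component of $Y^\lambda$. Suppose that, for every $i$, the cell in its $i$-presentation has the form $\{v_n\}$. Then $b$ is a point.
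\end{Lemma}

\begin{proof}
By Proposition \ref{prop:Z}, Lemma \ref{lem:string}(1) and \eqref{eq:tree}, the $i$-string through $Z(b)$ has length $n$, while $\langle\alpha_i,\lambda\rangle=-n$. So $\varphi_i(Z(b))=0$ for all $i$. Hence $Z(b)$ is a lowest weight element, and has dimension zero.
\end{proof}

\begin{Proposition}[{cf.\ \cite[\S6]{SW}}]\label{prop:bound}
Every irreducible constructible subset of $Y^\lambda$ other than $\{o\}$ has defect at least $1$.
\end{Proposition}

\begin{proof}
We use induction on $|\deg|$. It is enough to treat an irreducible component $b\ne\{o\}$. Suppose $\df b\le0$, and let $(E,C)$ be an $i$-presentation of $b$.

If $C\ne\{v_n\}$, then \eqref{eq:defect} gives $|\deg E|<|\deg b|$ and $\df E\le-|k|$. By induction $E=\{o\}$. This forces $n=0$ and $k=0$, so $C=\{v_0\}$, a contradiction. Hence Lemma \ref{lem:bottom} applies and $b$ is a point. But then $\df b=|\deg b|\ge1$.
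\end{proof}

\begin{Proposition}[{cf.\ \cite[\S7]{SW}}]\label{prop:two}
Let $b\in\fB^+$ have $i$-presentation $(E,C(k,n,j))$.
\begin{enumerate}
\item If $k\ne0$, then $b$ is one of the two points $\eta(t)^{\pm1}o$.
\item If $k=0$, then for $0\le a\le n$ the closure $b_a$ of $E_{C(0,n,a)}$ in its central fiber is a critical component, and $\deg b_a=\deg b_0-a\delta_i$.
\end{enumerate}
For each color $D$ there is exactly one point $b_D\in\Gr_H$ of degree $D$. It is a critical component, and $b_{D_i^\pm}=\eta(t)^{\pm1}o$.
\end{Proposition}

\begin{proof}
By \eqref{eq:defect}, $\df E=1-|k|$. If $k\neq0$, then Proposition \ref{prop:bound} gives $E=\{o\}$, so $n=0$ and $|k|=1$. If $k=0$, then every $b_a$ has defect $1$. A strictly larger irreducible closed set would have negative defect, so $b_a$ is a component. The degrees are given by Lemma \ref{lem:deg}(3) and \eqref{eq:tree}.

For the last statement, write $D=D_i^\pm$, and let $b$ be a component of degree $D$. By Proposition \ref{prop:bound} it is a point, so it is critical. If $k=0$ in its $i$-presentation, then $n-2j=\langle\alpha_i,\nu(D)\rangle=1$, so $j<n$. Then \eqref{eq:defect} gives $|\deg E|<0$, which is impossible. So (1) applies, and Lemma \ref{lem:deg}(1) finishes the proof.
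\end{proof}

\begin{Definition}\label{def:crystal}
The $i$-strings of $\fB$ are the following:
\begin{itemize}
\item the sequences $(b_0,\dots,b_n)$ from Proposition \ref{prop:two}(2);
\item their duals $(b_n^\vee,\dots,b_0^\vee)$;
\item the two sequences $(b_{D_i^+},\,b_{D_i^-}^\vee)$ and $(b_{D_i^-},\,b_{D_i^+}^\vee)$.
\end{itemize}
\end{Definition}

These sequences partition $\fB$, by uniqueness of $i$-presentations. They have the required weights by \eqref{eq:tree} and Lemma \ref{lem:deg}. This is the crystal structure of \cite[\S7]{SW}, with the rank one Levi subgroup described through its tree. In all three cases,
\begin{equation}\label{eq:degf}
\deg f_ib=\deg b-\delta_i\quad\text{whenever $f_ib$ is defined.}
\end{equation}

\subsection{Identifying the crystal}

Define $\Psi\colon\fB\to\CZ$ by
\[
\Psi(b)=Z(b),\qquad\Psi(b^\vee)=Z(b)^\vee\qquad(b\in\fB^+).
\]
For a color $D$, let $\theta_D$ be the dominant element of $W\nu(D)$.

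\begin{Proposition}\label{prop:cover}
The map $\Psi$ is a covering, and $\Psi(b_D)=z_{\nu(D)}$.
\end{Proposition}

\begin{proof}
The map preserves weights. Let $(b_0,\dots,b_n)$ be an $i$-string of the first kind, so that $b_n=E$. Fix $a$, and take a general point of $C(0,n,a)\times E$. By \eqref{eq:param} and Proposition \ref{prop:Z}, it gives a point $y\in Z(b_n)^\circ$ and an element $u\in\cO^\times$ with $\eta(u)y\in Z(b_a)^\circ$. Since $\eta(u)\in P_i(\cO)$, Lemma \ref{lem:string}(2) puts $Z(b_a)$ on the $i$-string through $Z(b_n)$. That string has length $d_i(y)=n$ by Lemma \ref{lem:string}(1). The $n+1$ cycles $Z(b_a)$ have distinct weights, so they exhaust it. Strings of the second kind are handled by duality.

By Lemma \ref{lem:deg}(1), the point $b_D$ lies in $\Gr^{\theta_D}\cap S^{\nu(D)}$. So $\Psi(b_D)=z_{\nu(D)}$. The same lemma gives $-\nu(D_i^\mp)=s_i\nu(D_i^\pm)$. Hence a string of the third kind maps to $(z_\mu,z_{s_i\mu})$ with $\mu=\nu(D_i^\pm)$. This is an $i$-string, because $\langle\alpha_i,\mu\rangle=1$.
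\end{proof}

Let $R\subset\bz^\cD$ be the subgroup generated by the $\delta_i$. The coroots $\nu(\delta_i)=\alpha_i^\vee$ are linearly independent, so $\nu$ is injective on each coset of $R$. For colors $D$ and $D'$, write $D\sim D'$ if $D-D'\in R$ and $\theta_D=\theta_{D'}$.

\begin{Theorem}\label{th:main}
Assume \textup{(A1)} and \textup{(A2)}.
\begin{enumerate}
\item Every connected component of $\fB$ contains an element $b_D$.
\item The map $\Psi$ restricts to an isomorphism from the connected component of $b_D$ onto $\CB(\theta_D)$.
\item The elements $b_D$ and $b_{D'}$ lie in the same connected component if and only if $D\sim D'$.
\end{enumerate}
Thus $\fB$ is the crystal of the $G^\vee$-module $\bigoplus_{D\in\cD/\sim}V(\theta_D)$, and Conjecture \ref{conj} holds.
\end{Theorem}

\begin{proof}
(1) Let $\mathfrak C$ be a connected component of $\fB$. First suppose it meets $\fB^+$, and choose $b\in\mathfrak C\cap\fB^+$ with $|\deg b|$ minimal. Suppose $b$ is not of the form $b_D$. Then for every $i$ it lies on a string of the first kind, and by minimality it is the last element of that string. By Lemma \ref{lem:bottom}, $b$ is a point. Since $b$ is critical, $|\deg b|=1$, so $b$ is some $b_D$ after all.

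If instead $\mathfrak C\subset\fB^-$, then its dual is a connected component contained in $\fB^+$. That component contains some $b_D$, and hence an element of $\fB^-$ by Definition \ref{def:crystal}. So this case does not occur.

(2) Let $\mathfrak C$ be the connected component of $b_D$. By Proposition \ref{prop:cover}, $\Psi$ restricts to a covering $\mathfrak C\to\CB(\theta_D)$. By \eqref{eq:degf}, all degrees on $\mathfrak C$ lie in $D+R$. If $b\in\mathfrak C$ has weight $\nu(D)$, then injectivity of $\nu$ on $D+R$ gives $\deg b=D$. Elements of $\fB^-$ have nonpositive degrees, so $b\in\fB^+$. Proposition \ref{prop:two} now gives $b=b_D$. Thus the fiber over $z_{\nu(D)}$ has one element. By Lemma \ref{lem:cover} the covering is bijective, so it is an isomorphism.

(3) If $b_{D'}\in\mathfrak C$, then $D'\in D+R$ and $\theta_{D'}=\theta_D$. Conversely, if $D\sim D'$, then $\mathfrak C$ has an element of weight $\nu(D')$ by (2). Its degree must be $D'$, so it is $b_{D'}$.

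The conjecture follows by Theorem \ref{th:boundary}.
\end{proof}

\begin{Corollary}\label{cor:count}
For $0\ne\gamma\in\bz_{\ge0}^\cD$, the number of critical components of degree $\gamma$ is
\[
\sum_{D\in\cD/\sim,\ \ \gamma\in D+R}\dim V(\theta_D)_{\nu(\gamma)} .
\]
\end{Corollary}

\begin{proof}
An element in the connected component of $b_D$ has degree $\gamma$ exactly when $\gamma\in D+R$ and its weight is $\nu(\gamma)$. Every element of degree $\gamma$ belongs to $\fB^+$.
\end{proof}

\begin{Corollary}\label{cor:bracket}
Within a connected component of $\fB$, a critical component $b$ is determined by its $\ii$-Lusztig datum. If $e_ib$ is defined, its datum is obtained from that of $b$ by the $i$-th lowering operator of $B(\infty)$. In particular, if $\ii$ is simply braided in the sense of \cite{SST}, then $e_i$ is given by the bracketing rule of that paper.
\end{Corollary}

\begin{proof}
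Combine Theorem \ref{th:main}(2) with Theorem \ref{th:kam}.
\end{proof}

\subsection{Positive characteristic}\label{ss:charp}

The applications to $L$-factors in \cite{SW} take place over finite fields. So let the ground field be any algebraically closed field. Interpret (A1) and (A2) scheme-theoretically: the orbit map $B\to X^\circ$ is an isomorphism, and $H\cap P_i\cong\Gm$.

\begin{Theorem}
Over such a field, parts \textup{(1)--(3)} of Theorem \ref{th:main} and Corollary \ref{cor:count} remain true. Hence Conjecture \ref{conj} also holds in the positive characteristic setting of \cite{SW}.
\end{Theorem}

\begin{proof}
The characteristic entered only through Theorem \ref{th:kam}. We used that theorem to identify MV cycles with elements of $\CZ$, and to obtain disjoint, dense, open, $B(\cO)$-stable subsets $Z^\circ\subset Z$ satisfying Lemma \ref{lem:string}.

We replace it by the theorem of Braverman and Gaitsgory \cite{BG}; see \cite[\S3.3]{XZ} for positive characteristic. It says the following. Let $Z^{(i)}$ be the open subset of $Z$ on which $d_i$ takes its generic value $d$. The nonempty sets $P_i(\cO)Z^{(i)}\cap S^{\lambda'}$ are dense in $d+1$ MV cycles. Taking these families as the $i$-strings makes the MV cycles of type $\theta$ into the crystal $\CB(\theta)$.

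Now let $Z^\circ$ be the set of points of $\bigcap_iZ^{(i)}$ that lie in no other MV cycle. These sets are disjoint, dense, open and $B(\cO)$-stable, and both parts of Lemma \ref{lem:string} follow directly from the statement just quoted. The rest of the proof is unchanged.
\end{proof}

\section{Examples: Calculating critical components using bracketing rules}\label{sec:ex}

We return to the varieties of Example \ref{ex:family}, over $\bc$. There $\delta_i=D_0+D_i$ and $\nu(D_i)=-s_i\nu(D_0)$, so the colors $D_i$ with $i\in I$ are all equivalent. They are not equivalent to $D_0$, because the $\Gm$-components of the coweights differ. By Theorem \ref{th:main}, $\fB$ is the crystal of
\[
V(\rho^\vee,1)\oplus V(\rho^\vee,-1).
\]

In one summand $b_{D_0}$ is the highest weight element, and it is the only element of $\fB^+$. In the other, the lowest weight element is $b_{D_0}^\vee$, and every other element is a critical component. The character of $V(\rho^\vee)$ is $e^{-\rho^\vee}\prod_\beta(1+e^\beta)$, where $\beta$ runs over the positive coroots. So, for nonnegative integers $k_i$ that are not all zero, the number of critical components of degree
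\[
\Bigl(\sum_ik_i-1\Bigr)D_0+\sum_ik_iD_i
\]
is the number of sets of positive coroots with sum $\sum_ik_i\alpha_i^\vee$. Each of them has dimension $\sum_ik_i-1$. Including $b_{D_0}$, there are $2^\ell$ critical components, where $\ell$ is the length of $w_0$.

\begin{Example}
Let $G_0=\PGL_3$ and $\ii=(1,2,1)$. A Lusztig datum $(c_1,c_2,c_3)$ lists the multiplicities of $\alpha_1^\vee$, $\alpha_1^\vee+\alpha_2^\vee$ and $\alpha_2^\vee$, so $k_1=c_1+c_2$ and $k_2=c_2+c_3$. Where it is defined, $e_1$ adds one to $c_1$. To apply $e_2$, form the string
\[
\underbrace{)\cdots)}_{c_2}\ \underbrace{(\cdots(}_{c_1}\ \underbrace{)\cdots)}_{c_3}
\]
and cancel matching pairs. If a left bracket survives, move one unit from $c_1$ to $c_2$. Otherwise add one to $c_3$. The connected component of $b_{D_0}^\vee$ consists of the two paths
\begin{gather*}
(0,0,0)\xrightarrow{e_1}(1,0,0)\xrightarrow{e_2}(0,1,0)\xrightarrow{e_2}(0,1,1)\xrightarrow{e_1}(1,1,1),\\
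(0,0,0)\xrightarrow{e_2}(0,0,1)\xrightarrow{e_1}(1,0,1)\xrightarrow{e_1}(2,0,1)\xrightarrow{e_2}(1,1,1).
\end{gather*}
Here $(0,0,0)$ stands for $b_{D_0}^\vee$, and $(1,0,0)$ and $(0,0,1)$ are the points $b_{D_1}$ and $b_{D_2}$. The data $(0,1,0)$ and $(1,0,1)$ are the two curves found in Example \ref{ex:family}. The remaining three data give two surfaces and a threefold. Together with $b_{D_0}$, these are all the critical components.
\end{Example}

\begin{thebibliography}{99}

\bibitem{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem{BNS} A.~Bouthier, B.~C.~Ng\^o and Y.~Sakellaridis, \emph{On the formal arc space of a reductive monoid}, Amer. J. Math. \textbf{138} (2016), 81--108.

\bibitem{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory and I.~Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. (N.S.) \textbf{8} (2002), 381--418.

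\bibitem{BG} A.~Braverman and D.~Gaitsgory, \emph{Crystals via the affine Grassmannian}, Duke Math. J. \textbf{107} (2001), 561--575.

\bibitem{GN} D.~Gaitsgory and D.~Nadler, \emph{Spherical varieties and Langlands duality}, Mosc. Math. J. \textbf{10} (2010), 65--137.

\bibitem{K1} J.~Kamnitzer, \emph{Mirkovi\'c--Vilonen cycles and polytopes}, Ann. of Math. (2) \textbf{171} (2010), 245--294.

\bibitem{K2} J.~Kamnitzer, \emph{The crystal structure on the set of Mirkovi\'c--Vilonen polytopes}, Adv. Math. \textbf{215} (2007), 66--93.

\bibitem{Kl} S.~L.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem{Kn} F.~Knop, \emph{The Luna--Vust theory of spherical embeddings}, Proceedings of the Hyderabad Conference on Algebraic Groups, Manoj Prakashan, 1991, 225--249.

\bibitem{Lun} D.~Luna, \emph{Grosses cellules pour les vari\'et\'es sph\'eriques}, Algebraic Groups and Lie Groups, Cambridge Univ. Press, 1997, 267--280.

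\bibitem{Lus} G.~Lusztig, \emph{Canonical bases arising from quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{3} (1990), 447--498.

\bibitem{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. (2) \textbf{166} (2007), 95--143.

\bibitem{SW} Y.~Sakellaridis and J.~Wang, \emph{Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. \textbf{35} (2022), 799--910.

\bibitem{SST} B.~Salisbury, A.~Schultze and P.~Tingley, \emph{Combinatorial descriptions of the crystal structure on certain PBW bases}, arXiv:1606.01978.

\bibitem{XZ} L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

\end{thebibliography}

\end{document}
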